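# The limit cycles of the 1:4 resonance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all configurations of limit cycles of Arnold's model of the 1:4 resonance, $\dot z=\varepsilon z+Az|z|^2+\bar z^3$. For all complex $\varepsilon$ and $A$, at most two limit cycles surround the origin and there are at most five in total, counted with multiplicity. Both bounds are sharp. We also determine the order in which the cycles bifurcate, and show that every fold of cycles and every saddle connection unfolds transversally. The proof uses a pencil of Dulac functions, in a way that still works when no member of the pencil satisfies the Bendixson–Dulac sign condition.

## 1. Introduction

The loss of stability of a periodic orbit near a resonance of order $q$ is modelled by a $\mathbb Z_q$-equivariant planar vector field. The bifurcations of these models are known for every $q\ne4$ [1, 7]. For $q=4$ the model is

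$$\dot z=\varepsilon z+Az|z|^2+\bar z^3,\qquad \varepsilon=\mu+i\omega,\quad A=a+ib. \tag{1}$$

Arnold posed the problem of describing its bifurcations in 1977 [1]. The accepted diagrams rest in part on the numerical work of Berezovskaya and Khibnik [4] and Krauskopf [10], and their completeness is conjectural. A basic gap is that the number of limit cycles of (1) has not been known.

**Previous results.**

- Neishtadt [12] analysed the nearly Hamiltonian case, in which $\mu$ and $a$ are small.
- Wang [14] determined the Hopf bifurcation at the nonzero foci, and Zegeling [16] proved uniqueness of the limit cycle around each of them.
- If $|a|>1$ or $|b|\le1$, at most one limit cycle surrounds the origin. See [3, 6, 7, 16].
- For $|b|>1$ there are examples with at least two limit cycles surrounding nine equilibria. Álvarez, Gasull and Prohens [3] gave two sufficient conditions for uniqueness in this range.

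To my knowledge, no explicit upper bound valid for all parameters was known.

If $\mu=a=0$, equation (1) is Hamiltonian and has no limit cycles. Otherwise its divergence $2\mu+4a|z|^2$ shows that periodic orbits require $\mu a<0$. Reversing time and rotating by $\pi/4$ replaces $(\varepsilon,A)$ by $(-\varepsilon,-A)$. So we assume throughout that $\mu>0>a$.

**Theorem A.** *The set of periodic orbits of (1) is one of the following, and each case occurs.*

- *(a) It is empty.*
- *(b) One hyperbolic stable cycle surrounding the origin.*
- *(c) One cycle of multiplicity two, surrounding nine equilibria.*
- *(d) Two nested hyperbolic cycles surrounding nine equilibria. The smaller is unstable and the larger is stable.*
- *(e) One hyperbolic stable cycle surrounding nine equilibria, and four hyperbolic unstable cycles, each surrounding one nonzero equilibrium.*

*In particular, the maximum number of limit cycles of (1) is five, and the maximum number surrounding the origin is two.*

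Conjugation and scaling reduce the case $\omega\neq0$ to $\omega=1$. We then call a cycle around the origin *inner* if it runs counterclockwise and *outer* if it runs clockwise. The remaining cycles are called *satellites*.

**Theorem B.** *Fix $A$ with $a<0$, and let $\varepsilon=\mu+i$ with $\mu>0$.*

1. *There is $\mu_1\in(0,\infty]$ such that an inner cycle exists exactly for $\mu<\mu_1$. If $b\ge-1$, there are no other cycles.*
2. *If $b<-1$, there are $\mu_2,\mu_3$ with $\mu_1\le\mu_2\le\mu_3<\infty$ such that the number of outer cycles is zero for $\mu<\mu_2$, two for $\mu_2<\mu<\mu_3$, and one for $\mu>\mu_3$. A nonhyperbolic cycle exists exactly when $\mu=\mu_2<\mu_3$, and it undergoes a nondegenerate fold.*
3. *Satellites exist for some $\mu$ if and only if $|a|<1$ and $b<-(1+a^2)/\sqrt{1-a^2}$. They then exist exactly for*
$$\mu_4<\mu<\frac{2a}{b+\sqrt{1-a^2}},\qquad\text{for some }\mu_4\ge\mu_3 .$$
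4. *Connections between hyperbolic saddles can occur only at $\mu_1$, $\mu_3$ and $\mu_4$. Each splits with nonzero speed as $\mu$ varies.*

The new results are the bound for $|b|>1$, the complete list of configurations, and the global ordering and transversality statements. We reprove the earlier results that we need. We do not determine the shape of the numerically computed boundary curves in the $A$-plane, and we do not treat higher-order terms, so Arnold's full versality conjecture is not claimed.

**Method.** Gasull and Giacomini [9], building on work of Cherkas, bound the number of cycles of a field $X$ by choosing a function $V$ of the radius for which $\dot V-kV\operatorname{div}X$ has a fixed sign. They then count the holes of $\{V\ne0\}$. We take $k=1$ and place the radial function $|z|^2$ in a pencil of such functions. If some member satisfies the sign condition, their argument applies. If none does, the expressions belonging to two generators of the pencil form a vector that turns monotonically. Each periodic orbit then gives rise to convex arcs in an auxiliary plane, and this convexity replaces the sign condition.

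Two ingredients come from the theory of Abel equations: testing linear combinations of two coefficients [2], and counting cycles through the stability of the nonhyperbolic ones in a rotated family [5, 15].

## 2. A pencil of Dulac functions

### Reduction to a cylinder

Put $\rho=|z|^2$ and $\phi=4\arg z$, and rescale time by a factor of 2. On the cylinder $\phi\in\mathbb R/2\pi\mathbb Z$, $\rho>0$, we obtain the field

$$X:\qquad \dot\phi=2Y,\qquad \dot\rho=\rho R,$$

where

$$Y=\omega+\rho g,\qquad R=\mu+\rho f,\qquad g=b-\sin\phi,\qquad f=a+\cos\phi .$$

An essential (noncontractible) periodic orbit corresponds to one cycle of (1) around the origin. A contractible one corresponds to four satellites. Multiplicity and stability are preserved. We call the lines $\phi=\text{const}$ *rays*.

Suppose $\omega=0$. If $|b|\le1$, the rays $g=0$ are invariant and $\phi$ is monotone between them, so there are no periodic orbits. If $|b|>1$, the equation $d\rho/d\phi=(\mu+\rho f)/(2g)$ is linear, with forward multiplier $\exp\big(\frac a2\int_0^{2\pi}d\phi/|g|\big)<1$. Thus (a) or (b) holds.

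From now on $\omega=1$. Set

$$S=\mu g-f,\qquad T=a-\cos\phi,\qquad \rho_*=\mu/|a| .$$

The functions $S$ and $T$ depend only on $\phi$. Direct computation gives

$$\operatorname{div}X=\mu+2a\rho=R+\rho T,\qquad \dot Y=\rho(S+TY),\qquad \rho S=\mu Y-R. \tag{2}$$

### Equilibria

Equilibria are the points where $Y=S=0$. In the coordinates $(\phi,Y)$, the linearization there has determinant $-2\rho S'$ and trace $\rho T$. So an equilibrium is a hyperbolic saddle if $S'>0$. We call it an *antisaddle* if $S'<0$.

The identity

$$(R-\mu-a\rho)^2+(Y-1-b\rho)^2=\rho^2 \tag{3}$$

shows that equilibria correspond to the positive roots of

$$Q(\rho)=(\mu+a\rho)^2+(1+b\rho)^2-\rho^2 .$$

At an equilibrium $\rho\cos\phi=-(\mu+a\rho)$ and $\rho\sin\phi=1+b\rho$, which gives $S'=-\rho Q'(\rho)/2$. Hence there is at most one saddle. Since $Q(0)>0$, the existence of an antisaddle forces

$$|A|>1,\qquad Q=(|A|^2-1)(\rho-\rho_s)(\rho-\rho_0),\qquad 0<\rho_s<\rho_0, \tag{4}$$

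with a saddle at $\rho_s$ and the antisaddle at $\rho_0$.

**Lemma 1.** *If $|A|>1$, all forward orbits enter a compact subset of the cylinder and remain there. This set can be chosen locally uniformly in $\mu$.*

*Proof.* For small $\rho$ we have $\dot\rho>0$. Let $\ell=af+bg\ge|A|^2-|A|>0$. Then $\ell'=ag-bf$, so

$$\frac{d}{dt}(\rho^2\ell)=2a\rho^3(f^2+g^2)+O(\rho^2).$$

This is negative for large $\rho$, because $f^2+g^2\ge(|A|-1)^2$. ∎

### The shape of closed orbits

A *circuit* is a periodic orbit of $X$, or a homoclinic orbit of a hyperbolic saddle together with that saddle. Every connection between hyperbolic saddles of (1) projects to a circuit.

**Lemma 2.**

1. *On an essential circuit, $Y\neq0$ except at the saddle. The circuit is therefore a graph over $\phi$. We call it inner if $Y>0$ and outer if $Y<0$. An outer circuit requires $b<-1$.*
2. *A contractible periodic orbit consists of an arc in $Y>0$ from a ray $\phi_-$ to a ray $\phi_+$, and an arc in $Y<0$ running back. On $[\phi_-,\phi_+]$ we have $g<0$, and $S$ has exactly one zero. The orbit surrounds exactly one equilibrium, an antisaddle.*

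*Proof.* Almost every ray is transverse to the circuit. By the Jordan curve theorem, consecutive crossings along such a ray have opposite directions. But $Y$ is affine in $\rho$, so it changes sign at most once on the ray. There is therefore exactly one crossing if the circuit is essential, and there are zero or two otherwise.

In the essential case the direction of the crossing is given by the winding number, so $Y$ does not change sign. At a zero of $Y$ we would have $\dot Y=\rho S=0$, so that point would be an equilibrium. Also, $Y\le0$ forces $g<0$. This proves part 1.

On a contractible periodic orbit, $\phi$ lifts to a periodic real function of time. Its critical points are nondegenerate, since $\ddot\phi=2\rho S\ne0$ there. It takes almost every value modulo $2\pi$ at most twice. Hence it has one minimum $\phi_-$ and one maximum $\phi_+$, with $\phi_+-\phi_-\le2\pi$ and $S(\phi_-)>0>S(\phi_+)$. Since $S$ has at most two zeros per period, counted with multiplicity, it has exactly one in this interval, and $S'<0$ there. The returning arc shows that $g<0$. ∎

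For periodic orbits, part 1 is known; see [8]. An inner cycle of (1) surrounds only the origin, and an outer cycle surrounds all equilibria.

### The pencil

For a function $V$, put

$$M[V]=\dot V-V\operatorname{div}X .$$

Along an orbit, put $m(t)=\exp\big(-\int_0^t\operatorname{div}X\,dt\big)$. As in [9], we use the identities

$$\frac{d}{dt}(mV)=mM[V],\qquad \operatorname{div}\frac XV=-\frac{M[V]}{V^2},\qquad \oint\operatorname{div}X\,dt=-\oint\frac{M[V]}V\,dt. \tag{5}$$

The last holds on periodic orbits that avoid $V=0$.

By (2), $M[\rho]=-\rho^2T$ and $M[\rho Y]=\rho^2S$. Thus, for constants $\alpha,\beta$,

$$M[\rho(\alpha Y-\beta)]=\rho^2(\alpha S+\beta T). \tag{6}$$

The curve $\phi\mapsto(S,T)$ is an ellipse. The origin lies strictly inside it exactly when

$$a^2+(b-2a/\mu)^2<1. \tag{$\star$}$$

**Lemma 3.** *If $(\star)$ fails, every periodic orbit is hyperbolic and there is no contractible circuit.*

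*Proof.* Choose $(\alpha,\beta)\ne0$ such that $\alpha S+\beta T\ge0$, with at most one zero per period. Let $V=\rho(\alpha Y-\beta)$. By (5) and (6), $mV$ is strictly increasing along any circuit. So $V$ can vanish at most once along the orbit, and it then passes from negative to positive values.

On a periodic orbit this forces $V\ne0$, and (5) gives hyperbolicity. On a homoclinic circuit we have $\beta\ne0$, because $S$ changes sign at the saddle. So $V$ has the same nonzero limit at both ends, and again $V\neq0$ on the circuit.

Suppose the circuit is contractible. Since $V/\rho$ is affine on rays, $V\ne0$ on the enclosed disc. Green's theorem for $X/V$ gives $\iint M[V]/V^2=0$, a contradiction. ∎

### What replaces the sign condition

If $(\star)$ holds, then for all $\phi$

$$W:=ST'-TS'=\mu\big(-1+a\cos\phi+(b-2a/\mu)\sin\phi\big)<0. \tag{7}$$

At an equilibrium this says $TS'>0$. So the saddle has positive trace and the antisaddle has negative trace. In the notation of (4),

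$$\rho_s<\rho_*/2<\rho_0. \tag{8}$$

Along an orbit, introduce

$$d\tau=\rho\,dt,\qquad G=\exp\int_0^\tau T\,d\tau .$$

By (5), $(m\rho Y,m\rho)$ is a constant multiple of $(Y/G,1/G)$. So the plane curve $(Y,G)$ records how the two generators of the pencil are transported. From $Y_\tau=S+TY$ and $G_\tau=TG$ we obtain the key identity

$$K:=Y_\tau G_{\tau\tau}-G_\tau Y_{\tau\tau}=GW\phi_\tau . \tag{9}$$

Under $(\star)$, $K$ has the sign of $-Y$. Wherever the curve is a graph,

$$\frac{d^2G}{dY^2}=\frac K{Y_\tau^3},\qquad \frac{d^2Y}{dG^2}=-\frac K{G_\tau^3}. \tag{10}$$

## 3. Inner cycles

**Proposition 4.** *An inner cycle is hyperbolic and stable, and it is the only periodic orbit. If there is an inner homoclinic circuit, its saddle satisfies $\rho_s\ge\rho_*$.*

*Proof.* Let $U=\rho Y+\rho-\rho_*$. Then

$$U_\rho=2Y,\qquad \dot U=2a\rho Y(\rho-\rho_*),\qquad M[U]=\mu U+2|a|(\rho-\rho_*)^2 .$$

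The set $\Omega=\{U>0\}$ meets each ray in an interval, possibly empty. On $\Omega$ we have $M[U]>0$. By (5), $\Omega$ is forward invariant and every periodic orbit in it is hyperbolic and stable. Green's theorem for $X/U$ shows that $\Omega$ contains no contractible periodic orbit and at most one essential one.

At a minimum of $U$ on an inner cycle we have $\rho=\rho_*$, so $U=\rho Y>0$. Hence every inner cycle lies in $\Omega$.

Suppose an inner cycle exists. Then $\Omega$ meets every ray. A point with $Y=0$ maximizes $U$ on its ray, so at such a point $U=\rho-\rho_*>0$. This has two consequences:

- A contractible periodic orbit would meet $\Omega$, and hence lie in $\Omega$. This is impossible.
- We have $\rho>\rho_*$, and hence $\dot U>0$, throughout $\{Y<0\}$. So there is no outer cycle.

Finally, consider an inner homoclinic orbit with $\rho_s<\rho_*$. As $t\to+\infty$, $U$ increases to $\rho_s-\rho_*<0$. So $U$ has a negative minimum at a regular point of the circuit. At that point $\rho=\rho_*$ and $U=\rho Y>0$, a contradiction. ∎

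## 4. Outer cycles

Let $P$ be the forward return map to a ray, in the coordinate $v=\log\rho$.

**Lemma 5.** *At a nonhyperbolic outer cycle, $P''<0$.*

*Proof.* By Lemma 3, $(\star)$ holds. Near the cycle, orbits solve $dv/d\phi=F:=R/(2Y)$. By (2),

$$F_v=-\frac{\rho S}{2Y^2},\qquad F_{vv}=\Big(\frac2Y-1\Big)F_v,\qquad F_v\,d\phi=-\frac SY\,d\tau=d\log\frac G{|Y|}.$$

The first variation is therefore $E=Y_0G/Y$, where $Y_0<0$ is the initial value of $Y$. Since $P'=1$, the curve $(Y,G)$ closes after one period. The second variational equation gives

$$P''=\oint F_{vv}E\,d\phi=\oint\Big(\frac2Y-1\Big)dE=Y_0\oint\frac{dG}{Y^2}. \tag{11}$$

The last step uses $2Y^{-1}d(G/Y)=Y^{-2}dG+d(G/Y^2)$.

Since $|a|<1$, $T$ has exactly two zeros per period, both simple. So the closed curve consists of two graphs with common endpoints: $Y=Y_1(G)$, along which $G$ increases, and $Y=Y_2(G)$, along which $G$ decreases. On an outer cycle $K>0$. By (10), $Y_1$ is strictly concave and $Y_2$ is strictly convex. Thus $Y_2<Y_1<0$ between the endpoints, and

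$$\oint\frac{dG}{Y^2}=\int_{\min G}^{\max G}\big(Y_1^{-2}-Y_2^{-2}\big)\,dG>0 .$$

Now (11) gives $P''<0$. ∎

**Proposition 6.** *If outer cycles exist, they form one of the configurations (b), (c), (d). In (c) and (d), the smallest outer cycle repels on its inner side.*

*Proof.* Let $v_1<v_2$ correspond to two outer cycles. We claim that $P(v)>v$ on $(v_1,v_2)$.

For $\nu\ge\mu$, let $P_\nu$ be the return map with $\mu$ replaced by $\nu$. This replacement leaves $Y$ unchanged and increases $\dot\rho$. The region outside the first cycle is therefore forward invariant. In that region $Y<0$ and $F$ is bounded. Hence $P_\nu$ is defined on $[v_1,v_2]$ and is strictly increasing in $\nu$. For large $\nu$ we have $R>0$ wherever $v\le v_2+1$, so $P_\nu(v)>v$ on $[v_1,v_2]$.

Suppose the claim fails. Take the largest $\nu\ge\mu$ for which $\min_{[v_1,v_2]}(P_\nu(v)-v)\le0$. This minimum equals zero. It is attained at an interior point: by assumption if $\nu=\mu$, and because $P_\nu(v_i)>v_i$ if $\nu>\mu$. At that point $P_\nu'=1$ and $P_\nu''\ge0$, contradicting Lemma 5. This proves the claim.

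It follows that there are at most two outer cycles. By Lemma 5, a nonhyperbolic one has multiplicity two, with $P(v)<v$ on both sides of it. So if there are two, both are hyperbolic, the smaller is unstable and the larger is stable. If there is only one and it is hyperbolic, it is stable, by Lemma 1 and the Poincaré–Bendixson theorem.

If $S$ did not change sign, the formula for $F_v$ would make all outer cycles hyperbolic with the same stability. So in cases (c) and (d), $S$ has two zeros. Since $g<0$, both give equilibria, and (1) has nine equilibria. ∎

## 5. Satellites

**Proposition 7.** *The field $X$ has at most one contractible periodic orbit. It is hyperbolic and unstable.*

*Proof.* Let $\gamma$ be such an orbit. By Lemma 3, $(\star)$ holds. Consider the two arcs of Lemma 2.

*Step 1: $Y$ has exactly one critical point on each arc.* At a critical point, $S=-TY$ and $K=-TGY_{\tau\tau}$. Since $K$ has a fixed nonzero sign on the open arc, the critical points are nondegenerate. Moreover $T$, and hence $S$, alternates in sign from one critical point to the next. But $S$ changes sign only once on the arc, so there are at most two critical points. Their number is odd, so there is one.

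*Step 2: a sign pattern.* For $y\in(Y_{\min},Y_{\max})\setminus\{0\}$, let $G_1(y)$ and $G_2(y)$ be the values of $G$ at the first and second passages through $Y=y$ on the relevant arc. Put $\Delta=\log(G_2/G_1)$. By (2),

$$\oint_\gamma\operatorname{div}X\,dt=\oint_\gamma T\,d\tau=\Delta(0^+)+\Delta(0^-). \tag{12}$$

By (9) and (10), on each arc $G_1$ is strictly concave and $G_2$ is strictly convex. The strictly convex function $G_2-G_1$ vanishes at the extreme value of $Y$. Consequently there are $y_-\le0\le y_+$ such that $D(y)=\operatorname{sgn}(y)\Delta(y)$ has the following signs, where some intervals may be empty.

| interval | $(Y_{\min},y_-)$ | $(y_-,0)$ | $(0,y_+)$ | $(y_+,Y_{\max})$ |
|---|---|---|---|---|
| sign of $D$ | $+$ | $-$ | $+$ | $-$ |

By convexity again, $y_+=0$ if $\Delta(0^+)\le0$, and $y_-=0$ if $\Delta(0^-)\le0$.

*Step 3: two integral identities.* On $\gamma$ we have $g<0$, so $Y<1$ and

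$$\frac{Y}{1-Y}\,d\tau=-\frac{d\phi}{2g}.$$

Since $\gamma$ is contractible, $\oint h(\phi)\frac Y{1-Y}\,d\tau=0$ for every continuous $h$. Take $h=T$ and then $h=S+T$, and use $(S+T)\,d\tau=dY+(1-Y)\,d\log G$. This gives

$$\oint\frac Y{1-Y}\,d\log G=0,\qquad \oint Y\,d\log G=0 .$$

For a smooth function $k$ with $k(0)=0$, Fubini's theorem gives $\oint k(Y)\,d\log G=\int k'(y)D(y)\,dy$. Hence

$$\int\frac{D(y)}{(1-y)^2}\,dy=\int D(y)\,dy=0. \tag{13}$$

*Step 4: conclusion.* Suppose $\Delta(0^+)\le0$ or $\Delta(0^-)\le0$. By Step 2 there is $y_0$ such that $D>0$ almost everywhere to its left and $D<0$ almost everywhere to its right. Then

$$\int D(y)\big[(1-y)^{-2}-(1-y_0)^{-2}\big]\,dy<0,$$

contradicting (13). So (12) is positive, and $\gamma$ is hyperbolic and unstable.

Two such orbits would bound an annulus without equilibria, by Lemma 2. A nonperiodic orbit in that annulus would converge to a contractible periodic orbit. This is impossible, since all of them repel. ∎

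**Proposition 8.** *If satellites exist, configuration (e) holds.*

*Proof.* There is no inner cycle, by Proposition 4. Both (4) and $(\star)$ hold, so Lemma 1 applies and the saddle has positive trace.

Choose a point outside the contractible cycle, inside all outer cycles if there are any, and off the stable manifold of the saddle. Its $\omega$-limit set is a periodic orbit or a polycycle through the saddle. A polycycle whose vertices are hyperbolic saddles of positive trace is repelling, so the second option is excluded. The contractible cycle also repels. Hence the orbit converges from inside to the smallest outer cycle. By Proposition 6, this is the only outer cycle, and it is hyperbolic and stable. ∎

Propositions 4, 6, 7 and 8 prove that the list in Theorem A is exhaustive. Section 7 shows that every case occurs.

## 6. Proof of Theorem B

We use the following standard facts; see [7, 13].

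- **Melnikov's formula.** At a homoclinic circuit, consider the displacement of the unstable separatrix from the stable one, measured to the left of the flow in the $(\phi,\rho)$-plane. Its $\mu$-derivative is a positive multiple of
$$I=\tfrac12\int m\,(X\wedge\partial_\mu X)\,dt=\int m\rho Y\,dt .$$
If $I\ne0$, the circuit is a limit of periodic orbits at nearby values of $\mu$.
- **The Andronov–Leontovich theorem.** Suppose a loop at a saddle of positive trace has the other two separatrices outside it. After a small perturbation, there is a periodic orbit near the loop exactly when the unstable separatrix passes outside the stable one.
- **Limit periodic sets.** If equilibria are isolated, a compact Hausdorff limit of periodic orbits is an equilibrium, a periodic orbit, or a union of equilibria and connecting orbits.

**Lemma 9.** *On every homoclinic circuit $I\ne0$. A contractible one gives rise to a nearby periodic orbit when $\mu$ increases, and to none when $\mu$ decreases.*

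*Proof.* For essential circuits this follows from Lemma 2. Suppose the circuit is contractible. Then $(\star)$ holds by Lemma 3. The enclosed equilibria have total index 1 if the other two separatrices lie outside the loop, and total index 2 otherwise. There is at most one other equilibrium, so the first case holds and the loop surrounds the antisaddle. Thus (4) and (8) apply. The loop runs counterclockwise in the $(\phi,\rho)$-plane, since $Y>0$ at the lower of its two crossings with a ray.

If a smooth function $V$ vanishes at the saddle, then $mV$ decays exponentially at both ends of the loop. So $\int mM[V]\,dt=0$. From (2) and (3),

$$M[R]=Y^2-Q(\rho),\qquad M[\rho Y+\rho-\rho_s]=\mu\rho Y+2|a|(\rho-\rho_s)(\rho-\rho_*/2).$$

The first identity and (4) give

$$\int m(\rho-\rho_s)(\rho-\rho_0)\,dt=\frac1{|A|^2-1}\int mY^2\,dt>0 .$$

By (8), $\rho-\rho_*/2$ is a convex combination of $\rho-\rho_s$ and $\rho-\rho_0$ with constant coefficients. The second identity therefore gives

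$$\mu I=-2|a|\int m(\rho-\rho_s)(\rho-\rho_*/2)\,dt<0 .$$

So the unstable separatrix moves outward as $\mu$ increases, and the Andronov–Leontovich theorem applies. ∎

Write $X_\mu$ for the field. If $\nu>\mu$, then $X_\nu$ crosses every essential cycle of $X_\mu$ outward, and $X_\mu$ crosses every essential cycle of $X_\nu$ inward.

**Part 1.** The function $H=\rho Y+\rho$ does not depend on $\mu$, and $\dot H=2\rho Y(\mu+a\rho)$. Fix a level curve of $H$ close to $\rho=0$. For small $\mu$ the flow crosses it inward, so an inner cycle exists. An inner cycle persists under perturbation, and it traps an inner cycle for every smaller positive $\mu$. This gives the interval $(0,\mu_1)$. If $b\ge-1$, there are no outer cycles, and hence no satellites by Proposition 8.

**Part 2.** Let $b<-1$. For large $\mu$ the flow crosses a fixed circle in $\{Y<0\}$ outward, so Lemma 1 gives an outer cycle. If $X_\mu$ has an outer cycle and $\nu>\mu$, then $X_\nu$ has a larger one that attracts from inside. That cycle is hyperbolic by Proposition 6. Thus outer cycles exist on a half-line with endpoint $\mu_2\ge\mu_1$, and a double cycle can occur only at $\mu_2$.

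Suppose $X_\nu$ has two outer cycles, and let $\mu_2<\mu<\nu$. Let $\gamma_1$ be the unstable cycle of $X_\nu$ and $\gamma$ the stable cycle of $X_\mu$. They are disjoint. If $\gamma$ were inside $\gamma_1$, then $X_\nu$ would have a third outer cycle between them. So $\gamma$ is outside $\gamma_1$. The annulus between them is backward invariant for $X_\mu$, and hence contains a second cycle of $X_\mu$.

The open set of parameters with two outer cycles is therefore an interval $(\mu_2,\mu_3)$. If it is empty, put $\mu_3=\mu_2$. It is bounded, because $S<0$ for large $\mu$.

If $\mu_2<\mu_3$, the annuli between the two cycles shrink as $\mu\downarrow\mu_2$. They leave an outer cycle at $\mu_2$, which cannot be hyperbolic. At any nonhyperbolic outer cycle, $P''<0<\partial_\mu P$. So it undergoes a nondegenerate fold, which in turn forces $\mu_2<\mu_3$.

**Part 3.** Let $\mathcal S$ be the open set of $\mu$ for which satellites exist. By Lemma 3 and Proposition 8, we may assume $|a|<1$ and $b<-1$. Put $s=\sqrt{1-a^2}$ and $\mu_\pm=2a/(b\pm s)$. Condition $(\star)$ means $\mu_-<\mu<\mu_+$. This interval contains $\mathcal S$, and throughout it there are two hyperbolic equilibria.

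Let $\mu^*$ be the right endpoint of a component of $\mathcal S$, and suppose that there are two hyperbolic equilibria at $\mu^*$. We claim that the contractible cycles accumulate, as $\mu\uparrow\mu^*$, on a contractible homoclinic circuit.

By Lemma 1, a subsequence has a compact Hausdorff limit. This limit avoids the antisaddle. It is not a periodic orbit, since $\mu^*\notin\mathcal S$. So it consists of the saddle and one or two homoclinic orbits. A cycle meets a transversal at most once, so the winding numbers of these orbits sum to zero. By (8), $\rho_s\le\rho_*/2$, so Proposition 4 excludes an inner one. Hence there is no outer one either. Two contractible loops would bound discs with disjoint interiors, each containing the only antisaddle. This proves the claim.

If $\mu^*<\mu_+$, the claim contradicts Lemma 9. Thus $\mathcal S$ is empty or is an interval $(\mu_4,\mu_+)$. Proposition 8 gives $\mu_4\ge\mu_3$.

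At $\mu=\mu_+$ there is an equilibrium of zero trace, with $(\cos\phi,\sin\phi)=(a,-s)$. At this point

$$S'=\frac{1+a^2+sb}{|b+s|}.$$

- If $1+a^2+sb>0$, this point is a hyperbolic saddle, and the antisaddle has negative trace. Lemma 3 forbids contractible circuits at $\mu_+$, so the claim shows that $\mathcal S=\emptyset$.
- If $1+a^2+sb=0$, then again $\mathcal S=\emptyset$, because satellites would persist under a small increase of $b$.
- If $1+a^2+sb<0$, this point is the antisaddle. Its trace crosses zero with nonzero speed, since $dT/d\mu=-gT'/S'\ne0$ along the branch of equilibria. Hopf's theorem gives periodic orbits near it, so $\mathcal S\ne\emptyset$.

**Part 4.** Transversality is Lemma 9. Consequently every homoclinic circuit is a limit of periodic orbits with the same winding number. Inside each of the intervals found above, and at the fold, the cycles of the corresponding type vary continuously and stay away from the saddle. So an inner circuit can occur only at $\mu_1$, and an outer one only at $\mu_3$. A contractible one can occur only at $\mu_4$, since Lemma 3 excludes $\mu_+$. ∎

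## 7. All five configurations occur

Case (a) occurs for $\omega=0$ and $|b|\le1$. Cases (b) and (e) occur by parts 1 and 3 of Theorem B. By part 2, case (c) occurs if (d) does.

Examples with two outer cycles are known [3]. For completeness we give one, using the perturbative approach of [12].

Take $b=-3/2$ and $(\mu,a)=\delta(\lambda,-1)$ with $\delta>0$ small. At $\delta=0$, the outer ovals $H=h$, for $h<2/5$, are

$$\rho=\frac{1+\sqrt{1+gh}}{|g|}.$$

Put $I_k(h)=\int_0^{2\pi}\rho^k\,d\phi$. The change of $H$ over one turn is $\delta(I_2-\lambda I_1)+O(\delta^2)$. By the Cauchy–Schwarz inequality and $\rho\ge1/|g|$,

$$I_2/I_1\ge I_1/(2\pi)\ge2/\sqrt5 .$$

We have $\partial_h\rho=1/(2Y)$. As $h\uparrow2/5$, the integrals $I_k'$ diverge to $-\infty$ and concentrate at the saddle, where $\rho=2/5$. So $I_2'/I_1'\to4/5<2/\sqrt5$, and $I_2/I_1$ is increasing near $h=2/5$. It also tends to $+\infty$ as $h\to-\infty$. Hence it takes some regular value $\lambda$ twice, which gives two outer cycles for small $\delta$. This completes the proof of Theorem A. ∎

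## 8. Symmetry of order $2n$

Labouriau and Murza [11] gave partial uniqueness criteria for the family

$$\dot z=|z|^{2n-4}\big(\varepsilon z+Az|z|^2\big)+\bar z^{\,2n-1}.$$

**Corollary.** *For every $n\ge2$ and all $\varepsilon,A$, this equation has at most two limit cycles around the origin and at most $2n+1$ in total, counted with multiplicity.*

*Proof.* With $\phi=2n\arg z$ and a change of time, the equation becomes $\dot\phi=nY$, $\dot\rho=\rho R$. Its divergence with respect to $\rho^{n-2}d\rho\,d\phi$ is $(n-1)\mu+na\rho$, so we may again assume $\mu>0>a$. Sections 2–5 apply with the following substitutions.

- Take $T=a-(n-1)\cos\phi$ and $F=R/(nY)$. Then $M[\rho^{n-1}(\alpha Y-\beta)]=\rho^n(\alpha S+\beta T)$.
- Let $(\star)$ mean that the ellipse $(S,T)$ encloses the origin. Then $W$ never vanishes. It is negative, because its mean is $-(n-1)\mu$.
- In Lemma 1, use $\rho^n\ell$.
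- In Proposition 4, use $U=\rho^{n-1}Y+(\rho^{n-1}-\rho_*^{n-1})/(n-1)$. It satisfies $U_\rho=n\rho^{n-2}Y$, $\dot U=na\rho^{n-1}Y(\rho-\rho_*)$ and
$$M[U]=\mu U+\tfrac{n|a|}{n-1}(\rho-\rho_*)(\rho^{n-1}-\rho_*^{n-1}).$$

A contractible orbit now corresponds to $2n$ satellites. ∎

## References

1. V. I. Arnold, Loss of stability of self-oscillations close to resonance and versal deformations of equivariant vector fields, *Funct. Anal. Appl.* 11 (1977). See also *Geometrical Methods in the Theory of Ordinary Differential Equations*, Springer, 1983.
2. M. J. Álvarez, A. Gasull, H. Giacomini, A new uniqueness criterion for the number of periodic orbits of Abel equations, *J. Differential Equations* 234 (2007).
3. M. J. Álvarez, A. Gasull, R. Prohens, Limit cycles for cubic systems with a symmetry of order 4 and without infinite critical points, *Proc. Amer. Math. Soc.* 136 (2008), 1035–1043.
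4. F. S. Berezovskaya, A. I. Khibnik, On the bifurcation of separatrices in the problem of stability loss of auto-oscillations near 1:4 resonance, *J. Appl. Math. Mech.* 44 (1980).
5. J. L. Bravo, M. Fernández, A. Gasull, Stability of singular limit cycles for Abel equations, *Discrete Contin. Dyn. Syst.* 35 (2015).
6. C.-Q. Cheng, Y.-S. Sun, Metamorphoses of phase portraits of vector field in the case of symmetry of order 4, *J. Differential Equations* 95 (1992).
7. S.-N. Chow, C. Li, D. Wang, *Normal Forms and Bifurcation of Planar Vector Fields*, Cambridge University Press, 1994.
8. B. Coll, A. Gasull, R. Prohens, Differential equations defined by the sum of two quasi-homogeneous vector fields, *Canad. J. Math.* 49 (1997).
9. A. Gasull, H. Giacomini, Upper bounds for the number of limit cycles of some planar polynomial differential systems, arXiv preprint, March 2008.
10. B. Krauskopf, The bifurcation set for the 1:4 resonance problem, *Experiment. Math.* 3 (1994), 107–128.
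11. I. S. Labouriau, A. C. Murza, Limit cycles for $\mathbb Z_{2n}$-equivariant systems without infinite equilibria, *Electron. J. Differential Equations* 2016, No. 122; arXiv:1510.00853.
12. A. I. Neishtadt, Bifurcations of the phase pattern of an equation system arising in the problem of stability loss of self-oscillations close to 1:4 resonance, *J. Appl. Math. Mech.* 42 (1978).
13. R. Roussarie, *Bifurcations of Planar Vector Fields and Hilbert's Sixteenth Problem*, Birkhäuser, 1998.
14. D. Wang, Hopf bifurcation at the nonzero foci in 1:4 resonance, *Acta Math. Sinica (N.S.)* 6 (1990).
15. X. Yu, J. Huang, C. Liu, Maximum number of limit cycles for Abel equation having coefficients with linear trigonometric functions, arXiv:2309.00510.
16. A. Zegeling, Equivariant unfoldings in the case of symmetry of order 4, *Serdica* 19 (1993).
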